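# Direct channel fidelity estimation at subexponential cost through adaptive local fiducials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Direct fidelity estimation compares a noisy $n$-qubit process with a target unitary using only single-qubit preparations and measurements. For arbitrary targets, existing guarantees require a number of channel uses that is a fixed power of the dimension $d=2^n$. We show that this exponential cost can be avoided. For every target unitary and every $\gamma>0$, the entanglement fidelity can be estimated to accuracy $\varepsilon$ from $d^{\gamma}\,\mathrm{poly}(1/\varepsilon)$ channel uses. The inputs are Pauli eigenstates, and the output qubits are measured individually, in a number of adaptive rounds that depends only on $\gamma$. The cost at fixed accuracy is therefore $d^{o(1)}$, and the same holds for the fidelity with any pure state. With Pauli measurements and no feed-forward, we lower the worst-case cost from the $d^2$ of joint fiducial grouping to $d^{0.772}$. We also prove that Pauli fiducials cannot reach $d^{o(1)}$, and that no protocol with local fiducials has a cost polynomial in both $n$ and $1/\varepsilon$.

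## I. Introduction

As quantum processors grow, it becomes necessary to characterize whole circuit windows, executed together with their crosstalk and idle errors. Direct fidelity estimation (DFE) [1,2] suits this task. It surrounds the window with single-qubit preparation and measurement fiducials, and it needs no twirling, inverse circuit or noise model.

The difficulty is the number of channel uses, which is of order $d^2=4^n$ for a generic target. Barberà-Rodríguez and Strauss [3] introduced joint fiducial grouping, in which compatible input–output Pauli pairs share one setting. Grouping helps when the target's weight is concentrated inside the groups, but it leaves the worst case at $d^2$. For pure target states, Acharya *et al.* [4] proved that Pauli shadows [5] need only $O(d^{0.9675})$ copies, and Ref. [6] reports $O(d^{0.7716})$. Applied to the Choi state, these results give $d^{1.935}$ and $d^{1.544}$ channel uses. To our knowledge they are the best bounds available for arbitrary targets.

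Much lower costs are known when the target or the task is restricted. Haar-typical states can be certified efficiently with single-qubit measurements [7,8], and Cao and Bai [9] determined their copy complexity for all fixed fidelity thresholds. Gupta, He and O'Donnell [10] certify every pure state with adaptive single-qubit measurements. Their test, however, is only guaranteed to accept states of infidelity $O(1/n)$, so it need not separate fidelity $0.99$ from $0.9$. Robust certification of all states was posed as an open problem in Refs. [10,11]. Fidelity estimation is at least as hard.

In this work, we prove that $d^{o(1)}$ channel uses suffice to estimate the fidelity of an arbitrary channel with an arbitrary target unitary. The fiducials remain local. The added resource is that a measurement axis may be any direction and may depend on earlier outcomes of the same shot. We show that Pauli fiducials alone cannot achieve this, and we also improve the best bound for them.

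The construction uses several known ideas. Measuring along an axis orthogonal to two Bloch vectors is the device of Ref. [10]. Our filter comes from polynomial approximations of the AND function [12], with degree traded against weight as in Ref. [13]. We use a sequential coupling of the kind introduced by Marton [14], and our concentration lemma is in the spirit of correlation rounding [15]. The new steps are to choose axes from delayed Bloch vectors, to prove exponential concentration for this choice, and to transport the filter along the resulting couplings.

Section II fixes the model and Section III describes the protocol. Section IV proves the guarantees and compares them with earlier bounds. Section V gives lower bounds, and Section VI concludes. Two lemmas are proved in the appendices.

## II. Direct fidelity estimation for channels

Let $U$ be a known $n$-qubit unitary and $\mathcal E$ an unknown CPTP map. Their entanglement fidelity is

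$$
F_e=\frac1{d^3}\sum_{P}\mathrm{Tr}\big[UPU^\dagger\,\mathcal E(P)\big]
=\frac1{d^2}\sum_{s,t\in\{0,1\}^n}\langle s|U^\dagger\,\mathcal E(|s\rangle\langle t|)\,U|t\rangle ,
\tag{1}
$$

where $P$ runs over Pauli strings. We write $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices, $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Frobenius norms, and $|z|$ for Hamming weight.

Grouped DFE samples the first expression in Eq. (1). If $\chi_G$ lists the target's Pauli-transfer coefficients in group $G$, Theorem 1 of Ref. [3] bounds the expected number of channel uses by

$$
O\Big(\frac1{\varepsilon^2\delta}+\frac{\log(1/\delta)}{d^2\varepsilon^2}\sum_G\kappa_G\Big),
\qquad \kappa_G=\frac{\|\chi_G\|_1^2}{\|\chi_G\|_2^2}.
\tag{2}
$$

We have $\kappa_G\ge\|\chi_G\|_2^2/\|\chi_G\|_\infty^2$ and $\sum_G\|\chi_G\|_2^2=d^2$. Hence no partition brings Eq. (2) below order $d^2$ when all nonidentity coefficients are $O(1/d)$. We work with the second expression in Eq. (1) instead.

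A *shot* with *local fiducials* prepares a product state, applies $\mathcal E$ once, and measures each qubit once along some axis. The axis may depend on earlier outcomes. The fiducials are *Pauli* if the inputs are Pauli eigenstates and all axes are coordinate axes. As in Eq. (2), the fiducials are ideal, the shots are independent uses of the same channel, and classical computation is not counted.

A *readout* of an operator $O$ is a randomized procedure of single-qubit measurements that returns a complex number $W$ with $\mathbb E W=\mathrm{Tr}(O\rho)$ on every state $\rho$.

Suppose one shot yields a real variable $X$ with $|\mathbb EX-F_e|\le\varepsilon/2$. The median of means then estimates $F_e$ within $\varepsilon$, with probability at least $1-\delta$, from

$$
N_{\rm ch}=O\big(V\varepsilon^{-2}\log(2/\delta)\big)
\tag{3}
$$

shots, where $V\ge1$ is any upper bound on $\mathbb EX^2$.

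## III. Adaptive input–output estimation

In a product basis, an operator is a sum of tensor products of matrix units. Diagonal factors are free to prepare or measure, while each off-diagonal factor multiplies the cost by a constant. We therefore seek expansions in which every term has few off-diagonal factors.

Throughout, $\eta\le1/12$ is the reciprocal of an integer. We use the following result [12]. There is an absolute constant $c_0\ge1$ such that, for every integer $g\ge1$ and real $\ell\ge1$, some real multilinear polynomial $Q$ of degree at most $c_0\sqrt{g\ell}$ approximates $t_1\cdots t_g$ within $e^{-\ell}$ on $\{0,1\}^g$. We set

$$
\Lambda=4c_0^2/\eta^2 .
$$

### A. Filtering the inputs

Let $\Pi$ be the $2^m\times2^m$ projector whose entries all equal $2^{-m}$. It can be approximated by a matrix that connects only nearby strings, with a weight that does not grow with $m$.

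**Lemma 1 (Filter).** *For all $m\ge1$ and $\ell\ge1$ there is a nonzero $\mu:\{0,1\}^m\to\mathbb R$ such that the matrix $\widetilde\Pi_{ww'}=\mu(w\oplus w')$ satisfies*

$$
\|\widetilde\Pi-\Pi\|\le e^{-\ell},\qquad \|\mu\|_1\le e^{\Lambda\ell},\qquad \mu(z)=0\ \text{ for }|z|>\eta(m+\Lambda\ell).
$$

*Proof.* Put $g=\lceil c_0^2\ell/\eta^2\rceil\le\Lambda\ell/2$. Split the bits into $g$ sets, possibly empty, of size at most $m/g+1$. Let $\Pi_i$ be the average of all bit-flip operators supported on the $i$th set. These are commuting projectors with product $\Pi$, so $\widetilde\Pi=Q(\Pi_1,\dots,\Pi_g)$ is within $e^{-\ell}$ of $\Pi$. In particular it is nonzero.

Since $\deg Q\le\eta g$, each monomial is an average of flips on at most $\eta(m+g)$ bits. Since $|Q|\le2$ on the cube, Möbius inversion bounds each degree-$k$ coefficient by $2^{k+1}$. Thus $\|\mu\|_1\le2\cdot3^g\le e^{\Lambda\ell}$. ∎

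The filter reduces channel estimation to the readout of rank-one operators.

**Lemma 2 (Input reduction).** *Suppose that for all unit vectors $a,b$ we have a readout of some $O$ with $\|O-|a\rangle\langle b|\,\|\le\beta$ and $\mathbb E|W|^2\le V$ on every state. Then, for every $\ell\ge1$, one shot with a Pauli-eigenstate input yields a real $X$ with*

$$
|\mathbb EX-F_e|\le e^{-\ell}+e^{\Lambda\ell}\beta,\qquad
\mathbb EX^2\le e^{2\Lambda\ell}\,4^{\eta(n+\Lambda\ell)}\,V .
$$

*Proof.* Let $\phi_k$ project onto $(|0\rangle+i^k|1\rangle)/\sqrt2$. Then $|0\rangle\langle1|=\frac12\sum_{k=0}^3i^k\phi_k$. Taking adjoints and tensor products gives

$$
|s\rangle\langle t|=2^{|s\oplus t|}\,\mathbb E[\zeta\phi]
$$

for a random product $\phi$ of Pauli eigenstates and a known phase $\zeta$.

Take $\mu$ from Lemma 1 with $m=n$. Draw $s$ uniformly, draw $z$ with probability $|\mu(z)|/\|\mu\|_1$, and set $t=s\oplus z$. Prepare $\phi$, apply $\mathcal E$, and run the readout of the operator $O_{st}$ associated with $a=U|t\rangle$ and $b=U|s\rangle$. Return

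$$
X=\|\mu\|_1\,\mathrm{sgn}\,\mu(z)\;2^{|z|}\,\mathrm{Re}(\zeta W).
$$

The second-moment bound follows from Lemma 1. The mean is the real part of

$$
\frac1d\sum_{s,t}\mu(s\oplus t)\,\mathrm{Tr}\big[O_{st}\,\mathcal E(|s\rangle\langle t|)\big].
$$

The operator $\mathcal E(|s\rangle\langle t|)$ has trace norm at most one. Replacing $O_{st}$ by $U|t\rangle\langle s|U^\dagger$ therefore changes this sum by at most $\|\mu\|_1\beta$. The sum then equals $\mathrm{Tr}(\widetilde\Pi C)$, where

$$
C_{st}=d^{-1}\langle s|U^\dagger\mathcal E(|s\rangle\langle t|)U|t\rangle .
$$

The matrix $C$ is the compression of the Choi state to the orthonormal vectors $U|s\rangle\otimes|s\rangle$. It is positive with trace at most one, and Eq. (1) reads $F_e=\mathrm{Tr}(\Pi C)$. Hence $|\mathrm{Tr}(\widetilde\Pi C)-F_e|\le e^{-\ell}$. ∎

### B. Choosing the readout axes

Fix unit vectors $a$ and $b$. If both gave uniformly random outcomes in some product basis, $|a\rangle\langle b|$ would equal $\Pi$ up to phases, and Lemma 1 would apply. We approach this situation adaptively.

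Set $m=\lceil\eta^2n\rceil$ and $R=\lceil n/m\rceil\le\eta^{-2}$. Divide the steps $k=1,\dots,n$ into $R$ consecutive *rounds* of $m$ steps, the last possibly shorter. A *schedule* $\omega$ consists of three independent ingredients:

- a uniformly random order $i_1,\dots,i_n$ of the qubits;
- independent flags $\theta_i\in\{0,1\}$ with $\Pr[\theta_i=1]=\eta$, which mark *probe* qubits;
- independent, uniformly random coordinate axes $\mathbf e_i$.

Let $|0;\mathbf n\rangle$ and $|1;\mathbf n\rangle$ be the $\pm1$ eigenvectors of $\mathbf n\cdot\boldsymbol\sigma$, with a fixed phase convention. Given $\omega$ and two strings $x,y\in\{0,1\}^n$, we define axes $\mathbf n_k$ recursively.

Let $a_k$ be the normalized vector obtained by applying $\langle x_l;\mathbf n_l|$ to qubit $i_l$ of $a$ for all $l\le k$. Define $b_k$ in the same way from $b$ and $y$. Let $\mathbf u_k(i)$ and $\mathbf u'_k(i)$ be the Bloch vectors of an unvisited qubit $i$ in $a_{k-1}$ and $b_{k-1}$, and set both to zero for $k\le0$.

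For a probe, take $\mathbf n_k=\mathbf e_{i_k}$. Otherwise choose, by any fixed rule, a unit vector with

$$
\mathbf n_k\perp\mathbf u_{k-m}(i_k),\qquad \mathbf n_k\perp\mathbf u'_{k-m}(i_k).
\tag{4}
$$

Because of the delay $m$, the axes of a round depend only on $\omega$ and on the entries of $x,y$ from earlier rounds. If a projection of $a$ or $b$ vanishes, the later axes are fixed arbitrarily, and the pair $(x,y)$ will receive coefficient zero.

### C. Estimating a sampled pattern

Consider operators of the form

$$
O=\mathbb E_\omega\sum_{x,y}c_\omega(x,y)\,E^\omega_{xy},\qquad
E^\omega_{xy}=\bigotimes_{k=1}^n|x_k;\mathbf n_k\rangle\langle y_k;\mathbf n_k|,
\tag{5}
$$

where the $k$th factor acts on qubit $i_k$.

**Lemma 3 (Readout).** *If $|c_\omega|\le A$ and $c_\omega(x,y)=0$ for $|x\oplus y|>6\eta n$, then $O$ has an $R$-round readout with $|W|\le A\,\eta^{-6\eta n}$.*

*Proof.* Put $K=6\eta n$ and $S=\sum_{|z|\le K}2^{|z|}$, so that $S\le(2en/K)^K\le\eta^{-6\eta n}$. Draw $\omega$, and draw a pattern $z$ with $|z|\le K$ with probability $2^{|z|}/S$. Proceed round by round.

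If $z_k=0$, measure qubit $i_k$ along $\mathbf n_k$ and call the outcome $x_k=y_k$.

If $z_k=1$, toss a fair coin for $x_k$ and set $y_k=1-x_k$. The factor $|x_k;\mathbf n_k\rangle\langle y_k;\mathbf n_k|$ equals $(\tau_1\pm i\tau_2)/2$, where $\tau_1,\tau_2$ are spin observables along axes orthogonal to $\mathbf n_k$. Measure one of them at random. Record its outcome as $\zeta_k$, multiplied by $\pm i$ in the case of $\tau_2$.

Return $W=S\,c_\omega(x,y)\prod_{k:z_k=1}\zeta_k$. Once $\omega$, $x$ and $y$ are fixed, so are all the axes. Given $\omega$ and $z=x\oplus y$, the event that $(x,y)$ is generated therefore contributes $2^{-|z|}\mathrm{Tr}(E^\omega_{xy}\rho)$ to $\mathbb E\prod_k\zeta_k$. Summing gives $\mathbb EW=\mathrm{Tr}(O\rho)$. ∎

## IV. Performance guarantees

We can now state the main result.

**Theorem 1 (Subexponential channel DFE).** *For every $\gamma\in(0,1)$ there are constants $C_\gamma$ and $R_\gamma$ with the following property. For every $n$-qubit unitary $U$ and all $\varepsilon,\delta\in(0,1)$, a protocol with Pauli-eigenstate inputs and at most $R_\gamma$ rounds of single-qubit measurements per shot returns $\widetilde F$ such that*

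$$
\Pr\big[\,|\widetilde F-F_e|>\varepsilon\,\big]\le\delta
$$

*for every CPTP map $\mathcal E$. It uses the channel*

$$
N_{\rm ch}=O\big(d^{\gamma}\,(4/\varepsilon)^{C_\gamma}\log(2/\delta)\big)
\tag{6}
$$

*times, with an absolute implied constant. If $\log(1/\varepsilon)\le\sqrt n$, letting $\gamma$ decrease with $n$ gives*

$$
N_{\rm ch}\le\exp\!\Big[O\Big(\frac{n(\log\log n)^{3/2}}{\sqrt{\log n}}\Big)\Big]\log\frac2\delta=d^{\,o(1)}\log\frac2\delta .
\tag{7}
$$

Define the precision levels

$$
\ell_0=\ln(4/\varepsilon),\qquad \ell_j=(2\Lambda)^j\ell_0 ,
$$

so that $\Lambda(\ell_0+\dots+\ell_R)\le\ell_{R+1}$. The theorem rests on the following statement, which is proved in Section IV A.

**Proposition 1.** *Suppose $\eta^6n\ge10^4\,\ell_{R+1}$. For all unit vectors $a,b$ there are coefficients $c_\omega(x,y)$, bounded by $e^{\Lambda(\ell_1+\dots+\ell_R)}$ and vanishing for $|x\oplus y|>6\eta n$, such that the operator in Eq. (5) satisfies $\|O-|a\rangle\langle b|\,\|\le4e^{-\ell_1}$.*

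*Proof of Theorem 1.* Choose $\eta$ with $14\eta\log_2(1/\eta)\le\gamma$, and put

$$
R_\gamma=\eta^{-2},\qquad C_\gamma=2+10^4\eta^{-6}(2\Lambda)^{1+\eta^{-2}} .
$$

Suppose first that the hypothesis of Proposition 1 holds. Use the readout of Lemma 3 in Lemma 2, with $\ell=\ell_0$. The bias is at most

$$
e^{-\ell_0}+4e^{\Lambda\ell_0-\ell_1}\le2e^{-\ell_0}=\varepsilon/2 .
$$

Since $\Lambda\ell_0\le n$, the second moment is at most

$$
e^{2\ell_{R+1}}\,16^{\eta n}\,\eta^{-12\eta n}\le e^{2\ell_{R+1}}\eta^{-14\eta n}\le d^\gamma(4/\varepsilon)^{C_\gamma-2}.
$$

If the hypothesis fails, then $n<10^4\eta^{-6}\ell_{R+1}$. In this case use the unbiased estimator of Theorem 2(a) below, which is proved independently. Its second moment is at most $e^n\le(4/\varepsilon)^{C_\gamma-2}$. In both cases Eq. (3) gives Eq. (6).

Finally, $C_\gamma=\exp[O(\eta^{-2}\log(1/\eta))]$. For large $n$, take $\eta^{-2}$ close to a sufficiently small multiple of $\log n/\log\log n$, and take $\gamma=14\eta\log_2(1/\eta)$. Then $C_\gamma\le n^{1/4}$, and Eq. (7) follows. ∎

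### A. Construction of the coefficients

We first treat a single round, of $m'\le m$ qubits, in a fixed product basis. Write

$$
a=\sum_x\sqrt{p(x)}\,|x\rangle\otimes a_x,\qquad b=\sum_y\sqrt{q(y)}\,|y\rangle\otimes b_y ,
$$

where $a_x,b_y$ are unit vectors and the sums run over the supports of $p$ and $q$. Let $\pi(x,w)$ and $\pi'(y,w')$ be couplings of $p$ and $q$ with the uniform distribution on $\{0,1\}^{m'}$. For a filter $\mu$ from Lemma 1 at level $\ell$, define

$$
\Gamma(x,w,w',y)=2^{m'}\,\pi(x,w)\,\frac{|\mu(w\oplus w')|}{\|\mu\|_1}\,\pi'(y,w').
\tag{8}
$$

This is a probability distribution with marginals $\pi$ and $\pi'$. The next lemma shows that, in approximating $|a\rangle\langle b|$, only the pairs $(x,y)$ that are likely under $\Gamma$ matter.

**Lemma 4 (One round).** *Let $O_{xy}$ be operators on the remaining qubits, and let $\bar\beta=\mathbb E_\Gamma\|O_{xy}-|a_x\rangle\langle b_y|\,\|$. There are real numbers $M_{xy}$ with $|M_{xy}|\le e^{\Lambda\ell}$ such that*

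$$
\Big\|\sum_{x,y}M_{xy}|x\rangle\langle y|\otimes O_{xy}-|a\rangle\langle b|\Big\|\le e^{-\ell}+3\big(e^{\Lambda\ell}\bar\beta\big)^{1/3}.
$$

The proof is in Appendix A.

We chain the distributions in Eq. (8) into a *reference process*, which serves only to define and analyze the coefficients. Draw $\omega$. Let $h_j$ consist of $\omega$ and the entries of $x,y$ in the first $j$ rounds, and let $a(h_j),b(h_j)$ be the corresponding conditional vectors. The history $h_{j-1}$ fixes the axes of round $j$. It therefore fixes the outcome distributions $p,q$ of that round in $a(h_{j-1})$ and $b(h_{j-1})$.

Construct $\pi$ one step at a time. Given the earlier steps, $(-1)^{x_k}$ has mean $\mathbf n_k\cdot\mathbf u_k(i_k)$. Couple $x_k$ optimally with a fresh fair bit $w_k$, so that

$$
\Pr[x_k\ne w_k\mid\text{earlier steps}]=\tfrac12\,|\mathbf n_k\cdot\mathbf u_k(i_k)| .
\tag{9}
$$

Construct $\pi'$ in the same way from $\mathbf u'_k$. Then draw the round's $(x,w,w',y)$ from Eq. (8), using the filter at level $\ell_j$. After $R$ rounds we have four strings of length $n$.

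By Eqs. (4) and (9), a disagreement between $x$ and $w$ requires a probe or a change of a Bloch vector during the delay. Such disagreements are rare, with overwhelming probability.

**Lemma 5 (Delayed axes).** *If $\eta^2n\ge1$, then in the reference process*

$$
\Pr\big[\,|x\oplus w|>2\eta n\,\big]\le3e^{-\eta^6n/3528},
$$

*and the same bound holds for $|y\oplus w'|$.*

The proof is in Appendix B.

*Proof of Proposition 1.* By Lemma 1, we always have $|w\oplus w'|\le\eta(n+\ell_{R+1})\le2\eta n$. Lemma 5 and the hypothesis on $n$ give

$$
\Pr\big[\,|x\oplus y|>6\eta n\,\big]\le6e^{-\eta^6n/3528}\le4e^{-\ell_{R+1}} .
\tag{10}
$$

We define operators $O(h_j)$ on the unvisited qubits, going backwards in $j$. For $j=R$ no qubits remain, and $|a(h_R)\rangle\langle b(h_R)|$ is a phase. Let $O(h_R)$ be this phase if $|x\oplus y|\le6\eta n$, and zero otherwise. Let $O(h_{j-1})$ be the operator that Lemma 4 builds from the operators $O(h_j)$, with $\ell=\ell_j$.

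Put

$$
\beta_j=\mathbb E\,\big\|O(h_j)-|a(h_j)\rangle\langle b(h_j)|\,\big\| ,
$$

with the expectation taken in the reference process. Equation (10) says that $\beta_R\le4e^{-\ell_{R+1}}$. Lemma 4 and Jensen's inequality give

$$
\beta_{j-1}\le e^{-\ell_j}+3\big(e^{\Lambda\ell_j}\beta_j\big)^{1/3}.
\tag{11}
$$

If $\beta_j\le4e^{-\ell_{j+1}}$, then $e^{\Lambda\ell_j}\beta_j\le4e^{-\Lambda\ell_j}\le e^{-3\ell_j}$, and so $\beta_{j-1}\le4e^{-\ell_j}$. By induction, $\beta_0\le4e^{-\ell_1}$.

The operator $O=\mathbb E_\omega O(h_0)$ is therefore within $4e^{-\ell_1}$ of $|a\rangle\langle b|$. It has the form of Eq. (5). Each coefficient is a product of one entry $M_{xy}$ per round and the final scalar $O(h_R)$, which gives the stated bound and support. ∎

Equation (11) explains why the readout uses few rounds. Each filter amplifies the errors of later rounds, so the levels $\ell_j$ must grow geometrically. It also explains why Lemma 5 needs an exponential tail and not merely a bound on the mean.

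### B. Improvement over grouped DFE

The bound of Eq. (2) can also be improved within its own measurement model.

**Theorem 2 (Pauli fiducials).** *For every target unitary, $F_e$ can be estimated within $\varepsilon$, with probability at least $1-\delta$, using Pauli fiducials without feed-forward and either*

*(a) $O(d^{1.094}\varepsilon^{-2}\log(2/\delta))$ channel uses, with an unbiased single-shot estimator, or*

*(b) $O(d^{0.772}(4/\varepsilon)^{C}\log(2/\delta))$ channel uses, for an absolute constant $C$.*

*Proof.* For a product $\phi=\bigotimes_i\phi_i$ of Pauli eigenprojectors, write $\hat\phi=\bigotimes_i(3\phi_i-I)$. Measure every qubit along a random coordinate axis and let $\phi$ be the outcome. Then $W=\mathrm{Tr}(O\hat\phi)$ is a readout of $O$ [5], and

$$
\mathbb E|W|^2\le(1+1/\sqrt2)^n\|O\|_2^2 .
\tag{12}
$$

This is the rate $d^{0.7716}$ reported in Ref. [6]. We derive it for completeness.

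Write $O=I\otimes O_0+\sum_j\sigma_j\otimes O_j$, and let $\mathbf r$ be the Bloch vector of the first measured qubit. Contracting with $3\phi_1-I$ gives $O'=O_0\pm3O_j$ with probability $(1\pm r_j)/6$. With $u=\|O_0\|_2$ and $v^2=\sum_j\|O_j\|_2^2$, Cauchy–Schwarz gives

$$
\mathbb E\|O'\|_2^2\le u^2+2uv+3v^2\le(2+\sqrt2)(u^2+v^2)=(1+1/\sqrt2)\|O\|_2^2 .
$$

Iterating on the conditional state proves Eq. (12).

For (a), prepare a uniformly random product $\phi$ of Pauli eigenstates and read out $O=U\hat\phi U^\dagger/d$, as in process shadows [16]. Since $\mathbb E[\hat\phi\otimes\phi]=d^{-2}\sum_PP\otimes P$, the mean is $F_e$ by Eq. (1). Unitarity gives $\|O\|_2^2=(5/4)^n$. The second moment is thus at most $[5(2+\sqrt2)/8]^n\le d^{1.094}$.

For (b), apply Lemma 2 with $\ell=\ell_0$, $\beta=0$ and $V=(1+1/\sqrt2)^n$. The bias is at most $\varepsilon/4$, and the second moment is at most $d^{0.7716+2\eta}(4/\varepsilon)^{3\Lambda}$. Take $\eta=1/5000$. Both claims now follow from Eq. (3). ∎

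The table compares worst-case guarantees at fixed $\varepsilon$ and $\delta$. Each entry also bounds the number of fiducial configurations executed, since a shot uses only one.

| Protocol | Fiducials | Channel uses |
|---|---|---|
| Standard and grouped DFE [1–3] | Pauli | $d^2$ |
| Ref. [4] applied to the Choi state | Pauli | $d^{1.935}$ |
| Ref. [6] applied to the Choi state | Pauli | $d^{1.544}$ |
| Theorem 2(a) | Pauli | $d^{1.094}$ |
| Theorem 2(b) | Pauli | $d^{0.772}$ |
| Theorem 1 | adaptive local | $d^{o(1)}$ |

Theorem 2(a) keeps the usual $\varepsilon^{-2}$ dependence. The last two rows accept a controlled bias and a higher power of $1/\varepsilon$.

**Corollary 1 (Pure target states).** *For every $n$-qubit pure state $\psi$ and every state $\rho$, adaptive single-qubit measurements estimate $\langle\psi|\rho|\psi\rangle$ with the copy counts of Eqs. (6) and (7). In particular, any two fixed fidelity thresholds can be separated with $d^{o(1)}$ copies.*

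*Proof.* Use Proposition 1 and Lemma 3 with $a=b=\psi$, and return $\mathrm{Re}\,W$. If the hypothesis of the proposition fails, use Eq. (12). The bias and second moment obey the bounds in the proof of Theorem 1. ∎

## V. Limits of local fiducials

Theorem 1 goes beyond Pauli measurements, and its power of $1/\varepsilon$ grows as $\gamma$ decreases. Both features are unavoidable.

**Theorem 3.** *Consider protocols that succeed with probability at least $2/3$ and may adapt within and between shots.*

*(a) For some $n$-qubit target, accuracy $1/3$ with Pauli fiducials requires $\Omega(1.07^n)$ channel uses.*

*(b) Let $1\le k\le n$ and $g=\lfloor n/k\rfloor$. For a Haar-random target, with probability tending to one as $n\to\infty$, accuracy $4^{-k}/5$ with arbitrary local fiducials requires $\Omega\big((g/4)^{k/2}/(n\log n)\big)$ channel uses.*

Part (a) adapts to channels the superpositions of product states used in Refs. [6,10]. Part (b) is a cruder channel analogue of the lower bound of Cao and Bai [9], but it allows feed-forward within a shot.

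*Proof.* We exhibit two channels whose fidelities differ by more than twice the accuracy. If every shot separates them by total variation distance at most $\Delta$, then $N$ shots separate them by at most $N\Delta$. Success therefore requires $N\ge1/(3\Delta)$.

(a) Let $H=(\sigma_1+\sigma_2+\sigma_3)/\sqrt3$ and

$$
U=|0\rangle\langle0|\otimes I+|1\rangle\langle1|\otimes H^{\otimes(n-1)} .
$$

Compare $U$ with $U(\sigma_3\otimes I)$. Their fidelities with $U$ are $1$ and $0$. On a product input $\bigotimes_i|\varphi_i\rangle$, the probabilities of a product outcome $\bigotimes_i|s_i\rangle$ differ by at most

$$
2\,|\langle s_1|0\rangle\langle s_1|1\rangle|\prod_{i\ge2}|\langle s_i|\varphi_i\rangle\langle s_i|H|\varphi_i\rangle| .
$$

The Bloch rotation of $H$ has diagonal entries $-1/3$ and off-diagonal entries $2/3$. For $i\ge2$, summing a factor over a Pauli basis thus gives $1/\sqrt3$ or $(\sqrt5+1)/\sqrt{12}$, both below $1/1.07$. The corresponding sum for the first qubit is at most one. Summing from the last measured qubit to the first yields $\Delta\le1.07^{-(n-1)}$.

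(b) Choose $k$ disjoint sets $B$ of $g$ qubits and define

$$
\mathcal T=\prod_B\Big(\mathrm{id}-\frac1g\sum_{i\in B}\sum_{j=1}^3\sigma_j^{(i)}(\cdot)\,\sigma_j^{(i)}\Big),\qquad
\mathcal T_0=\mathcal T-(-2)^k\mathcal D ,
$$

where $\mathcal D$ is the completely depolarizing channel. In the expansion $\mathcal T_0=\sum_Pt_P\,P(\cdot)P$ we have $\sum_Pt_P=0$, $\sum_P|t_P|\le2\cdot4^k$ and $t_I\ge1/2$. Hence $\mathcal T_0=\lambda(\mathcal N_+-\mathcal N_-)$ for Pauli channels $\mathcal N_\pm$ and some $\lambda\in[1/2,4^k]$. The channels $\mathcal N_\pm(U\cdot U^\dagger)$ differ in fidelity by $t_I/\lambda\ge4^{-k}/2$.

Let $S$ be a pure product projector. The factor of $\mathcal T$ on $B$ maps $S_B$ to $-(2/g)\sum_{i\in B}S_B^{(i)}$, where $S_B^{(i)}$ has qubit $i$ replaced by its orthogonal state. These $g$ projectors are mutually orthogonal. The operator $\mathcal T_0(S)$ is the traceless part of $\mathcal T(S)$, so $\|\mathcal T_0(S)\|_2\le(4/g)^{k/2}$.

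Write a Haar vector $\varphi$ as a normalized Gaussian vector. For traceless Hermitian $T$ and $t\ge1$, Bernstein's inequality gives

$$
\Pr\big[\,|\langle\varphi|T|\varphi\rangle|>2t\|T\|_2/d\,\big]\le2e^{-ct}+e^{-cd}
$$

for an absolute $c>0$. Take $O(n^2)$ pure qubit states whose convex hull contains the Bloch ball of radius $1-1/n$. Every pure qubit projector is a real combination of these with total absolute weight at most $(1-1/n)^{-1}$.

Apply a union bound over the $e^{O(n\log n)}$ products of net states, with $t$ a large multiple of $n\log n$. Extending by multilinearity loses a factor $(1-1/n)^{-2n}\le16$. With probability tending to one, all pure product projectors $\phi,S$ therefore satisfy

$$
\big|\mathrm{Tr}[\mathcal T_0(S)\,U\phi U^\dagger]\big|=O(n\log n)\,(4/g)^{k/2}/d .
$$

An adaptive shot has $d$ outcomes, each a pure product projector, and $\lambda\ge1/2$. Thus $\Delta=O(n\log n)(4/g)^{k/2}$. ∎

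Taking $k=\lceil\log n\rceil$ in part (b) excludes any bound polynomial in both $n$ and $1/\varepsilon$. Taking $g=\lceil1/\gamma\rceil$ and $n=gk\to\infty$ shows that Eq. (6) requires $C_\gamma\ge\frac14\log_2(1/\gamma)-O(1)$.

## VI. Conclusion

Estimating the fidelity of a circuit window with local fiducials does not require exponentially many channel uses. With feed-forward, $d^{o(1)}$ uses suffice for every target unitary and every noise channel, and the window is still applied once and left unchanged. With Pauli fiducials, the worst-case exponent of $d$ at fixed accuracy lies between $0.097$ and $0.772$.

These are statements about scaling. The constants in Theorems 1 and 2(b) are very large, and the classical processing is exponential in general. We assume ideal fiducials, including the storage of unmeasured qubits between rounds. For few-qubit gates and targets with sparse Pauli-transfer matrices, grouped DFE remains the natural choice, and Theorem 2(a) is our only bound with small constants.

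The main open question is the gap between Eq. (7) and Theorem 3(b). In particular, Corollary 1 gives robust certification of all states at subexponential cost, but it does not decide whether polynomially many copies suffice at fixed thresholds.

## Appendix A: Proof of Lemma 4

We use the following form of the Schur test. Suppose a nonnegative matrix $K$ has row sums at most $\tau p(x)$ and column sums at most $\tau q(y)$. Then $K_{xy}/\sqrt{p(x)q(y)}$ has operator norm at most $\tau$. Indeed, by Cauchy–Schwarz,

$$
\sum_{x,y}\frac{K_{xy}|f_x||g_y|}{\sqrt{p(x)q(y)}}
\le\Big(\sum_{x,y}\frac{K_{xy}|f_x|^2}{p(x)}\Big)^{1/2}\Big(\sum_{x,y}\frac{K_{xy}|g_y|^2}{q(y)}\Big)^{1/2}\le\tau\|f\|\|g\| .
$$

*Transporting the filter.* Define

$$
T_{xw}=\frac{\pi(x,w)}{\sqrt{2^{-m'}p(x)}},\qquad T'_{yw'}=\frac{\pi'(y,w')}{\sqrt{2^{-m'}q(y)}} .
$$

By the Schur test these are contractions. They map the uniform unit vector to $\sqrt p$ and $\sqrt q$, respectively. Hence $M^0=T\widetilde\Pi T'^{\mathsf T}$ is within $e^{-\ell}$ of $\sqrt p\sqrt q^{\,\mathsf T}$.

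Put $A=e^{\Lambda\ell}$, and write $\Gamma(x,y)$ for the $(x,y)$ marginal of Eq. (8). Since $\Gamma(x,y)\le\min\{p(x),q(y)\}$,

$$
|M^0_{xy}|\le\frac{A\,\Gamma(x,y)}{\sqrt{p(x)q(y)}}\le A .
\tag{A1}
$$

*Removing bad rows and columns.* Let $\beta_{xy}=\|O_{xy}-|a_x\rangle\langle b_y|\,\|$ and fix $\tau>0$. Obtain $M$ from $M^0$ by setting to zero

- every row $x$ with $\sum_y\Gamma(x,y)\beta_{xy}>\tau p(x)$, and
- every column $y$ with $\sum_x\Gamma(x,y)\beta_{xy}>\tau q(y)$.

By Markov's inequality, the removed rows have $p$-mass at most $\bar\beta/\tau$, and the removed columns have $q$-mass at most $\bar\beta/\tau$. Therefore

$$
\big\|M-\sqrt p\sqrt q^{\,\mathsf T}\big\|\le e^{-\ell}+2\sqrt{\bar\beta/\tau}.
$$

The maps $|x\rangle\mapsto|x\rangle\otimes a_x$ and $|y\rangle\mapsto|y\rangle\otimes b_y$ are isometries. The same quantity thus bounds the distance between $\sum_{x,y}M_{xy}|x\rangle\langle y|\otimes|a_x\rangle\langle b_y|$ and $|a\rangle\langle b|$.

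*Inserting the operators $O_{xy}$.* Replacing $|a_x\rangle\langle b_y|$ by $O_{xy}$ adds a block matrix. Its norm is at most that of the scalar matrix $|M_{xy}|\beta_{xy}$, which is at most $A\tau$ by Eq. (A1) and the Schur test. The total error is at most

$$
e^{-\ell}+2\sqrt{\bar\beta/\tau}+A\tau .
$$

Choosing $\tau=(\bar\beta/A^2)^{1/3}$ proves the lemma. If $\bar\beta=0$, take $M=M^0$. ∎

## Appendix B: Proof of Lemma 5

Equations (4) and (8) are symmetric in the two sides, so it suffices to treat $(x,w)$.

The reference process can be run as an experiment on one copy of $a$. At step $k$, reveal $i_k$, $\theta_{i_k}$ and $\mathbf e_{i_k}$, measure qubit $i_k$ along $\mathbf n_k$ to obtain $x_k$, and draw $w_k$. At the end of each round, draw that round's $(w',y)$ from Eq. (8) conditioned on $(x,w)$. This uses only data already revealed.

Let $\mathcal F_k$ be the record after step $k$, including $(w',y)$ if the step ends a round. Then $\mathbf u_k(\cdot)$ is $\mathcal F_{k-1}$-measurable. Define

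$$
\mathbf r_k=\mathbf u_k(i_k),\qquad \mathbf v_k=\mathbf u_{k-m}(i_k),\qquad
\boldsymbol\xi_{i_k}=\frac3\eta\,\theta_{i_k}(-1)^{x_k}\,\mathbf e_{i_k}.
$$

We need two facts.

(i) The flag and probe axis of qubit $i_k$ are independent of $(\mathcal F_{k-1},i_k)$. Hence $\mathbb E[\boldsymbol\xi_{i_k}\mid\mathcal F_{k-1},i_k]=\mathbf r_k$.

(ii) Let $\mathcal G_k$ be generated by $\mathcal F_k$ and the entire family $(\boldsymbol\xi_i)$, indexed by qubit. Given $\mathcal G_k$, the order of the unvisited qubits is uniform.

To prove (ii), note that given $\mathcal F_k$ this order is uniform and independent of the unvisited flags and probe axes. Fix the order, flags and probe axes. Sum the Born probabilities over all later nonprobe outcomes and classical random choices, from last to first. What remains is the Born distribution of the probes, along their fixed axes, in the state $a_k$. This distribution does not depend on the order.

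We use Azuma's inequality: a sum of $n$ martingale differences bounded by $B$ exceeds $t$ with probability at most $e^{-t^2/(2nB^2)}$.

*Step 1: a prediction scores equally well now and $m$ steps later.* For a qubit $i$ unvisited before step $k$, let

$$
f_k(i)=|\mathbf u_k(i)|^2-2\,\mathbf u_k(i)\cdot\boldsymbol\xi_i .
$$

This function is $\mathcal G_{k-1}$-measurable, and $|f_k|\le7/\eta$. Set

$$
Z=\sum_{k=1}^{n-m}\big[f_k(i_{k+m})-f_k(i_k)\big].
$$

Let $\bar f_{k,l}$ be the average of $f_k$ over the $n-l$ qubits unvisited after step $l$. By (ii), the expectation of the $k$th summand given $\mathcal G_l$ equals

- zero for $l<k$,
- $\bar f_{k,l}-f_k(i_k)$ for $k\le l<k+m$, and
- the summand itself for $l\ge k+m$.

Consider the passage from $l-1$ to $l$. The summands $k=l$ and $k=l-m$ each change by at most $14/\eta$. The only others that change have $l-m<k<l$ and $k\le n-m$, so there are at most $n-l$ of them. Each changes by

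$$
|\bar f_{k,l}-\bar f_{k,l-1}|=\frac{|\bar f_{k,l}-f_k(i_l)|}{n-l+1}\le\frac{14}{\eta(n-l+1)} .
$$

The Doob martingale $\mathbb E[Z\mid\mathcal G_l]$ thus starts at zero and has increments at most $42/\eta$. Therefore

$$
\Pr[Z>\eta^2n]\le e^{-\eta^6n/3528}.
\tag{B1}
$$

*Step 2: the Bloch vectors drift little.* Let $Z'$ be obtained from $Z$ by replacing each $\boldsymbol\xi_{i_k}$ with $\mathbf r_k$. Since $\mathbf v_k=0$ for $k\le m$,

$$
Z'=\sum_{k=1}^n|\mathbf r_k-\mathbf v_k|^2-\sum_{k>n-m}|\mathbf r_k|^2 ,
$$

$$
Z'-Z=2\sum_{k=1}^n\big(\mathbf v_k-\mathbf 1_{k\le n-m}\,\mathbf r_k\big)\cdot(\boldsymbol\xi_{i_k}-\mathbf r_k).
$$

By (i), the last expression is a sum of martingale differences for $(\mathcal F_k)$, each bounded by $16/\eta$. Hence

$$
\Pr[Z'-Z>\eta^2n]\le e^{-\eta^6n/512}.
\tag{B2}
$$

Outside the events in Eqs. (B1) and (B2),

$$
\sum_k|\mathbf r_k-\mathbf v_k|^2\le2\eta^2n+m\le4\eta^2n ,
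$$

and Cauchy–Schwarz gives $\sum_k|\mathbf r_k-\mathbf v_k|\le2\eta n$.

*Step 3: counting disagreements.* At a nonprobe step, $\mathbf n_k\cdot\mathbf v_k=0$ by Eq. (4). Equation (9) then gives

$$
\Pr[x_k\ne w_k\mid\mathcal F_{k-1},i_k]\le\tfrac12\eta+\tfrac12|\mathbf r_k-\mathbf v_k| .
$$

Outside the two events above, these conditional probabilities sum to at most $3\eta n/2$. By Azuma's inequality, $|x\oplus w|$ exceeds their sum by more than $\eta n/2$ with probability at most $e^{-\eta^2n/8}$. A union bound over the three events completes the proof. ∎

## References

[1] S. T. Flammia and Y.-K. Liu, Direct fidelity estimation from few Pauli measurements, Phys. Rev. Lett. **106**, 230501 (2011).

[2] M. P. da Silva, O. Landon-Cardinal and D. Poulin, Practical characterization of quantum devices without tomography, Phys. Rev. Lett. **107**, 210404 (2011).

[3] J. Barberà-Rodríguez and A. Strauss, Direct channel fidelity estimation through joint fiducial grouping, arXiv:2608.18548.

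[4] J. Acharya, A. Dharmavarapu, Y. Liu and N. Yu, Sublinear copies suffice for fidelity estimation with Pauli measurements, arXiv:2609.35547.

[5] H.-Y. Huang, R. Kueng and J. Preskill, Predicting many properties of a quantum system from very few measurements, Nat. Phys. **16**, 1050 (2020).

[6] S. Senge, LAIF: Autoresearch for the rest of us, arXiv:2612.01141, Sec. 10.30.56.

[7] H.-Y. Huang, J. Preskill and M. Soleimanifar, Certifying almost all quantum states with few single-qubit measurements, arXiv:2404.07281.

[8] A. Coladangelo, J. Li and J. Slote, Robust quantum state certification and uncertainty principles for total influence, arXiv:2607.27184.

[9] Y. Cao and G. Bai, Sharp transitions of copy complexity in local certification of typical pure states, arXiv:2611.34742.

[10] M. Gupta, W. He and R. O'Donnell, Few single-qubit measurements suffice to certify any quantum state, arXiv:2506.11355.

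[11] A. Coladangelo, J. Li, J. Slote and E. Wu, The power of two bases: Robust and copy-optimal certification of nearly all quantum states with few-qubit measurements, arXiv:2602.11616.

[12] H. Buhrman, R. Cleve, R. de Wolf and C. Zalka, Bounds for small-error and zero-error quantum algorithms, Proc. FOCS (1999).

[13] A. Bogdanov and C. Williamson, Approximate bounded indistinguishability, Proc. ICALP (2017).

[14] K. Marton, Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration, Ann. Probab. **24**, 857 (1996).

[15] P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, Proc. SODA (2012).

[16] J. Kunjummen, M. C. Tran, D. Carney and J. M. Taylor, Shadow process tomography of quantum channels, Phys. Rev. A **107**, 042403 (2023).
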